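\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}\newcommand{\s}{\sigma}\newcommand{\x}{\xi}
\newcommand{\om}{\omega}\newcommand{\iy}{\infty}
\newcommand{\K}{\mathcal K}\newcommand{\A}{\mathcal A}\newcommand{\C}{\mathcal C}
\newcommand{\sect}[1]{\begin{center}{\bf #1}\end{center}}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}.}
\newcommand{\qed}{\hfill$\Box$\medskip}
\begin{document}

\sect{Wiener-Hopf and Toeplitz determinants with arbitrary Fisher-Hartwig exponents}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The asymptotics of Wiener-Hopf determinants with Fisher-Hartwig singularities have been known for a restricted range of exponents. We find the complete asymptotic expansion for any number of singularities and all complex exponents for which the symbol is defined as a distribution. It is a sum, over all representations of the symbol, of a single series with polynomial coefficients. The proof applies equally to Toeplitz determinants, for which this form had been conjectured. For locally integrable symbols we also show that the leading terms are given by the Basor-Tracy formula under a smoothness assumption whose exponent is best possible.
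\end{abstract}

\sect{I. Introduction}

Szeg\H o's strong limit theorem and its continuous version can be stated together. In the Wiener-Hopf case, which we call (W), the symbol $\s(\x)$ is a function on the line, and $W_R(\s)-I$ is the operator on $L^2(0,R)$ with kernel $(\s-1)^\wedge(x-y)$, where
\[\hat f(x)=\frac1{2\pi}\int f(\x)\,e^{-ix\x}\,d\x.\]
In the Toeplitz case (T) the symbol has period $2\pi$, $R$ is an integer and $W_R(\s)$ is the matrix $(\hat\s(x-y))_{0\le x,y<R}$. Integrals in $\x$ are then taken over a period and integrals in $x$ are sums. In both cases we put
\[D_R(\s)=\frac{\det_2W_R(\s)}{G_2(\s)^R},\qquad
G_2(\s)=\exp\frac1{2\pi}\int(\log\s-\s+1)\,d\x,\]
where $\det_2(I+K)=\det\,(I+K)e^{-K}$. In (T) this is the ordinary determinant divided by the $R$th power of the geometric mean. For $s\ge1/2$ let $\K_s$ be the Banach algebra of functions with
\[\|V\|_s=\|\hat V\|_{L^1}+\|(1+|x|)^s\,\hat V\|_{L^2}<\iy.\]
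For $s>1/2$ it is the Sobolev space $H^s$. We call $V$ {\it smooth} if it lies in every $\K_s$, and we write $V_+$ and $V_-$ for its parts with frequencies $x\ge0$ and $x<0$. The limit theorem says that for $V\in\K_{1/2}$
\begin{equation}D_R(e^V)\to E(e^V)=\exp\int_{x>0}x\,\hat V(x)\,\hat V(-x)\,dx\qquad(R\to\iy).\label{szego}\end{equation}

To describe singular symbols we use the functions
\[\begin{array}{llll}
{\rm(W)}&\rho(u)=u/(1+u),&\kappa(u)=1-(1+u)^{-2},&\ell(x)=(1-e^{-x})/x,\\[.5ex]
{\rm(T)}&\rho(u)=1-e^{-u},&\kappa(u)=1-e^{-u},&\ell(x)=1/x.\end{array}\]
Logarithms and powers have their principal values, so that for $\Re u>0$
\begin{equation}\log\rho(u)=-\int_{x>0}\ell(x)\,e^{-ux}dx,\qquad
\log\kappa(u)=-\int_{x>0}x\,\ell(x)^2e^{-ux}dx.\label{logs}\end{equation}
A Fisher-Hartwig symbol, together with its logarithm, is given by
\begin{equation}\log\s(\x)=V(\x)+\sum_{j=1}^N\Big(\al_j\log\rho(i(\x-\x_j))+\be_j\log\rho(-i(\x-\x_j))\Big),\label{symbol}\end{equation}
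where the real numbers $\x_j$ are distinct (modulo $2\pi$ in (T)). The pure symbols, with $N=1$, $\x_1=0$ and $V=0$, are
\[\s_{\al,\be}=\Big(\frac{\x-0i}{\x-i}\Big)^\al\Big(\frac{\x+0i}{\x+i}\Big)^\be\quad\mbox{and}\quad
\varphi_{\al,\be}=(1-e^{-i\x})^\al(1-e^{i\x})^\be.\]
The symbol is locally integrable when all $\Re(\al_j+\be_j)>-1$. If $V$ is smooth then near $\x_j$ it is a smooth multiple of a homogeneous function of degree $\al_j+\be_j$. It therefore continues analytically, as a distribution, to the connected set
\[\Lambda=\{(\al,\be)\in\mathbb C^{2N}:\ \al_j+\be_j\ne-1,-2,\ldots\ \mbox{for all }j\},\]
and $D_R(\s)$ is analytic there.

With $\mathsf G$ the Barnes function, put $g(\al,\be)=\mathsf G(1+\al)\mathsf G(1+\be)/\mathsf G(1+\al+\be)$. The Fisher-Hartwig formula is $D_R(\s)\sim E\,R^{\Omega}$, where $\Omega=\sum\al_j\be_j$ and
\[E=E(e^V)\prod_j\frac{g(\al_j,\be_j)}{\kappa'(0)^{\al_j\be_j}}\,e^{-\al_jv_j^+-\be_jv_j^-}
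\prod_{j\ne l}\kappa(i(\x_l-\x_j))^{-\al_j\be_l},\]
\[v_j^\pm=\int_{x>0}x\,\ell(x)\,\hat V(\pm x)\,e^{\pm i\x_jx}dx.\]
This cannot always hold, because a symbol has many representations. Let $k\in\mathbb Z^N$ have $\sum k_j=0$, as it will throughout, and put $\theta_k=\sum k_j\x_j$. Replace $(\al,\be)$ by $(\al+k,\be-k)$, and replace $V$ by $V+2i\sum k_j\arctan(\x-\x_j)$ in (W) and by $V-i\theta_k$ in (T). Then $\s$ is unchanged, while $G_2$ is multiplied by $e^{-i\theta_k}$. A superscript $k$ will indicate that a quantity is computed from this representation. Thus
\begin{equation}\Omega^k=\Omega-\sum k_j(\al_j-\be_j)-|k|^2.\label{Omega}\end{equation}
Basor and Tracy \cite{BT} proposed adding the contributions of those $k$ for which $\Re\Omega^k$ takes its largest value, which we denote by $\Omega^*$.

In (T) Ehrhardt \cite{E} settled the case of a single such $k$. Deift, Its and Krasovsky \cite{DIK1} proved the Basor-Tracy conjecture for integrable symbols when none of the leading $E^k$ is zero. They also relaxed the smoothness assumption \cite{DIK2} to $\sum|x|^s|\hat V(x)|<\iy$, where $s$ has to exceed a quantity which is at least $1+\frac14\sum(\Re(\al_j-\be_j))^2$. For rougher symbols there are bounds on cumulants \cite{BD}. Kozlowski \cite{K} computed the first corrections and was led to conjecture that shifts by $k$ govern the lower order terms too. Ivanov and Abanov \cite{IA} checked an expansion of this kind formally to the tenth order for a symbol with two jumps. They list its proof, its extension to general symbols and the polynomial form of its coefficients as open problems.

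Less has been known in (W). Basor and Widom \cite{BW} found the asymptotics for $\s_{\al,\be}$ when $|\Re(\al\pm\be)|<1$, and we refer to them for the earlier special cases. The strongest result we know of is Kozlowski's \cite{K}. It allows several singularities and assumes that $V$ is analytic, that $|\Re(\al_j-\be_j)|<1$ and that $\Re(\al_j+\be_j)>-1/2$. (He indicates that $-1$ may replace $-1/2$ when $\s-1\in L^1$.)

We shall prove the following two theorems, each in both cases (W) and (T).

\hd{Theorem 1} If $V$ is smooth and $(\al,\be)\in\Lambda$ then as $R\to\iy$
\begin{equation}D_R(\s)\sim\sum_k e^{-iR\theta_k}\,R^{\Omega^k}E^k\Big(1+\frac{c_1^k}R+\frac{c_2^k}{R^2}+\cdots\Big).\label{main}\end{equation}
Here $c_m$ is a polynomial in the $\al_j$, the $\be_j$ and the first $m$ derivatives of $V_--V_+$ at the $\x_j$. Its coefficients are smooth functions of the distinct points $\x_j$.\medskip

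The meaning is that for every $A$ the error is $O(R^{-A})$ if we keep the finitely many terms with $\Re\Omega^k-m>-A$. This holds uniformly on compact sets of exponents and distinct points, if each term that qualifies somewhere on the set is kept. No $E^k$ is assumed to be nonzero. When the leading ones vanish, the Basor-Tracy rule is to be applied to those $k$ with $E^k\ne0$.

\hd{Theorem 2} Let $s\ge1/2$ and $V\in\K_s$. If $\Re(\al_j+\be_j)>-1$ and $|\Re(\al_j-\be_j)|<s+1$ for all $j$ then
\begin{equation}D_R(\s)=\sum_{\Re\Omega^k=\Omega^*}e^{-iR\theta_k}\,R^{\Omega^k}E^k+o(R^{\Omega^*}).\label{lead}\end{equation}
The number $s+1$ is best possible: if $N=1$, $\al>\be>0$ and $\al-\be>s+1$, then $R^{-\al\be}D_R(\s)$ is unbounded for some $V\in\K_s$.\medskip

In particular, when all $|\Re(\al_j-\be_j)|<3/2$ nothing is required of $V$ beyond the hypothesis of (\ref{szego}). This range contains those of \cite{BW} and \cite{K}. For the symbol of \cite{BW}, Theorem 1 and formula (\ref{c1}) below give the following.

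\hd{Corollary} If $\al+\be\ne-1,-2,\ldots$ then
\[D_R(\s_{\al,\be})=(R/2)^{\al\be}\Big[g(\al,\be)\Big(1+\frac{\al\be(\al+\be)}R\Big)+O(R^{-2})\Big].\]

Our starting point is that of \cite{BW}: regularize the symbol, use the Borodin-Okounkov identity and write the Hankel kernels as Laplace transforms. For small imaginary exponents we reduce the result, to any order, to a finite determinant. Its expansion in minors produces the sum over $k$, much as in the work of Gavrylenko and Lisovyy \cite{GL} on tau functions. We then show that $D_R$ grows at most like a power of $R$ anywhere in $\Lambda$. Since the error for small exponents is smaller than any power, the two-constants theorem carries the expansion to all of $\Lambda$. (Analyticity in the exponents is used for the leading term in \cite{BW} and \cite{DIK2}.) Theorem 2 will follow from Theorem 1 and an upper bound of exactly the right order.

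\sect{II. The case of small imaginary exponents}

Suppose $\log\s\in\K_{1/2}$, and put $\s^\pm=\exp\,(\log\s)_\pm$ and $b=\s^-/\s^+$. Let $X=(0,\iy)$ in (W) and $X=\{\frac12,\frac32,\ldots\}$ in (T). The Borodin-Okounkov identity is
\begin{equation}D_R(\s)=E(\s)\,\det\,(I-H\tilde H),\label{BO}\end{equation}
where $H$ and $\tilde H$ have kernels $\hat b(R+x+y)$ and $(1/b)^\wedge(-R-x-y)$ on $L^2(X)$. See \cite{BO} for (T), and \cite{BC} and the appendix of \cite{BW} for (W). The only Fisher-Hartwig asymptotics we take as known are those which come from the exact formula of B\"ottcher and Silbermann \cite{BS}: for small $\al$ and $\be$,
\begin{equation}D_R(\varphi_{\al,\be})\sim g(\al,\be)\,R^{\al\be}.\label{pure}\end{equation}

In this section $V$ is smooth and all $\al_j,\be_j$ lie in $i[-\delta_0,\delta_0]$, with $\delta_0$ small. Let $\s_\ep$ be obtained from (\ref{symbol}) by replacing each $\rho(u)$ by $\rho(u+\ep)$. Our estimates will be uniform in the exponents, in $0<\ep\le1$ and on compact sets of distinct points $\x_j$. The function $b$ belonging to $\s_\ep$ has the form
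\[b(\x_j+\eta)=(\ep+i\eta)^{\al_j}(\ep-i\eta)^{-\be_j}F_j(\eta),\]
where $F_j$ is nonzero and smooth in $(\eta,\ep)$ for small $\eta$ and $0\le\ep\le1$. Fix an integer $M\ge3$, and let $f_j$ be the polynomial of degree less than $M$ with $F_j(\eta)=f_j(i\eta)+O(\eta^M)$.

We work on the sum of $2N$ copies of $L^2(0,\iy)$, labelled $1j$ and $2j$. Let $w$ be multiplication by the functions which vanish for $u\le\ep$ and otherwise equal
\[w_{1j}(u)=\frac{\sin\pi\be_j}\pi\,\frac{(u+\ep)^{\al_j}}{(u-\ep)^{\be_j}}\,e^{-R(u+i\x_j)},\qquad
w_{2j}(u)=\frac{\sin\pi\al_j}\pi\,\frac{(u+\ep)^{\be_j}}{(u-\ep)^{\al_j}}\,e^{-R(u-i\x_j)}.\]
Let $\C$ have kernel $1/(u+v)$ in the positions $(1j,2j)$ and $(2j,1j)$, and zero elsewhere. Since $\|\C\|=\pi$, we have $\|w\|\,\|\C\|\le1/2$ if $\delta_0$ is small. The substitution $u\to u/R$ shows that
\[\det\,(I-w\C)=\prod_j\Delta(\al_j,\be_j;R\ep),\]
where the function $\Delta$ is the same in (W) and (T).

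Put $h(u)=\int_Xe^{-xu}dx$, which is $1/u$ in (W) and $1/(2\sinh(u/2))$ in (T). Let $S$ be the kernel whose only nonzero entries are
\begin{align*}
S_{1j,2l}(u,v)&=\frac{f_j(u)}{f_l(-v)}\,h(u+v+i(\x_j-\x_l))-\frac{\delta_{jl}}{u+v},\\
S_{2l,1j}(u,v)&=h(u+v+i(\x_j-\x_l))-\frac{\delta_{jl}}{u+v}.\end{align*}
These are analytic at the origin. We define two finite matrices, indexed by a label together with an integer in $[0,M)$. The matrix $\Sigma$ consists of the Taylor coefficients of $u^av^{a'}$ in the entries of $S$. The matrix $\A$ consists of the numbers obtained by applying an entry of $(I-w\C)^{-1}w$ to $v^{a'}$ and integrating against $u^a$. The latter are $O(R^{-a-a'-1})$, since a factor $e^{-Ru/2}$ can be taken out on each side.

\hd{Lemma 1} If $\delta_0$ is small enough, independently of $M$, then for $\s_\ep$
\[\det\,(I-H\tilde H)=\det\,(I-w\C)\,\big[\det\,(I-\A\Sigma)+O(R^{2-M})\big].\]

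\hd{Proof} For a polynomial $f$ and $x>0$, folding the contour around the cut $\eta=-iu$, $u\ge\ep$, shows that the Fourier transform of $(\ep+i\eta)^\al(\ep-i\eta)^{-\be}f(i\eta)$ is
\[\frac{\sin\pi\be}\pi\int_\ep^\iy\frac{(u+\ep)^\al}{(u-\ep)^\be}\,f(u)\,e^{-xu}du.\]
Subtract from $b$ these model functions, with $f=f_j$ and $\eta=\x-\x_j$, each multiplied by a smooth cutoff equal to 1 near $\x_j$. The $n$th derivative of $(\ep+i\eta)^\al(\ep-i\eta)^{-\be}$ is $O(|\eta|^{-n})$, so the $M$th derivative of the difference is bounded in $L^2$. Removing the cutoffs changes the transforms by $O(x^{-M-1})$. The same applies to $1/b(-\x)$, with $\al_j$ and $\be_j$ interchanged and with the Taylor polynomial of $1/f_j(-u)$ in place of $f_j$.

Choose $\delta$ so that for $|u|,|v|\le2\delta$ the kernel $S$ is analytic and bounded and $\frac12\le|f_j(u)/f_j(0)|\le2$. Redefine $f_j(u)$ to be 1 for real $u$ with $|u|>\delta$. This, and the use of $1/f_j(-u)$ itself for its Taylor polynomial, again cost $O(x^{-M-1})$. Let $U$ and $\tilde U$ be the bounded operators from $N$ copies of $L^2(0,\iy)$ to $L^2(X)$ with kernels $e^{-x(u+i\x_j)}$ and $e^{-x(u-i\x_j)}$. We have shown that $H$ and $\tilde H$ differ from
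\[H_0=U\,{\rm diag}\big(w_{1j}(u)f_j(u)\big)\,U^t,\qquad
\tilde H_0=\tilde U\,{\rm diag}\big(w_{2j}(u)/f_j(-u)\big)\,\tilde U^t\]
by operators with kernels $r(R+x+y)$, where $\int_{x\ge1}|x^Mr(x)|^2dx=O(1)$.

The kernel $r(R+x+y)(1+y)$ has Hilbert-Schmidt norm $O(R^{3/2-M})$. The kernels of $\tilde H$ and $H_0$, divided by $1+x$ or $1+y$, have bounded Hilbert-Schmidt norm. Hence $H\tilde H-H_0\tilde H_0$ has trace norm $O(R^{2-M})$. As $f_j(0)$ does not depend on $M$, one choice of $\delta_0$ gives $\|H_0\tilde H_0\|\le1/2$ for all $M$. So with relative error $O(R^{2-M})$ our determinant is $\det(I-H_0\tilde H_0)$. The kernel of $U^t\tilde U$ is $h(u+v+i(\x_j-\x_l))$, and permuting the factors cyclically gives
\[\det\,(I-H_0\tilde H_0)=\det\,(I-w(\C+S)).\]
(For $\ep>0$ all these products are trace class, as one sees by writing $h$ as an integral over $X$ of kernels of rank one.)

Now move a factor $e^{-Ru/2}$ from the left of $\C+S$ to the right. Let $S_M$ be the Taylor polynomial of $S$ of degree less than $M$ in each variable. Then $e^{-Ru/2}(S-S_M)e^{-Rv/2}$ has trace norm $O(R^{-M})$. On $[0,\delta]^2$ this follows by summing the power series, because for $a\ge M$ the norm of $u^ae^{-Ru/2}$ in $L^2(0,\delta)$ is $O(\delta^aR^{-M})$. Outside this square the decomposition into kernels of rank one gives an exponentially small bound. Factoring out $\det(I-w\C)$ and replacing $S$ by $S_M$ leaves $\det(I-\A\Sigma)$.\qed

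\hd{Lemma 2} With $\A$ and $\Sigma$ evaluated at $\ep=0$,
\[D_R(\s)=E\,R^\Omega\,\big[\det\,(I-\A\Sigma)+O(R^{2-M})\big].\]

\hd{Proof} Fix $R$ and let $\ep\to0$. The symbols $\s_\ep$ are uniformly bounded and $\log\s_\ep\to\log\s$ in $L^2$, so $D_R(\s_\ep)\to D_R(\s)$. The matrices $\Sigma$ converge, and so do the $\A$, since $w$ converges strongly. By (\ref{logs}),
\begin{equation}E(\s_\ep)\sim E(e^V)\prod_je^{-\al_jv_j^+-\be_jv_j^-}\prod_{j,l}\kappa(2\ep+i(\x_l-\x_j))^{-\al_j\be_l}.\label{Eep}\end{equation}
In view of (\ref{BO}) and Lemma 1, it remains to show that
\begin{equation}(2\tau)^{-\al\be}\Delta(\al,\be;\tau)\to g(\al,\be)\qquad(\tau\to0).\label{Delta}\end{equation}
Apply Lemma 1 to $\s=\varphi_{\al,\be}$. Since $\A=O(1/R)$, it gives
\[D_R(\s_\ep)=(1-e^{-2\ep})^{-\al\be}\,\Delta(\al,\be;R\ep)\,(1+O(1/R))\]
uniformly in $\ep$. Hence for every large $R$ each limit point of the left side of (\ref{Delta}) equals $R^{-\al\be}D_R(\varphi_{\al,\be})(1+O(1/R))$. Now use (\ref{pure}).\qed

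The function $\Delta$ describes the Painlev\'e V transition studied in \cite{CIK}. At $\ep=0$ the blocks of $w\C$ are essentially the operator $L$ of \cite{BW}, which is associated with the Whittaker kernel \cite{BOl}. What we need about them can be had from homogeneity alone. For the rest of this section $\ep=0$.

\hd{Lemma 3} The matrix $\A$ is block diagonal in $j$. With the subscript dropped from $\al_j$ and $\be_j$, its $j$th block is
\[R^{-a-a'-1}\begin{pmatrix}z_jA_{aa'}&B_{aa'}\\B_{a'a}&z_j^{-1}\tilde A_{aa'}\end{pmatrix},\qquad z_j=e^{-iR\x_j}R^{\be-\al}.\]
We have $A_{00}=\Gamma(1+\al)/\Gamma(\be)$, $\tilde A_{00}=\Gamma(1+\be)/\Gamma(\al)$ and $B_{00}=\al\be$. All of $A_{aa'}/A_{00}$, $\tilde A_{aa'}/\tilde A_{00}$ and $B_{aa'}$ are polynomials in $\al$ and $\be$.

\hd{Proof} By the Neumann series each entry is a sum of integrals
\[\int u_1^a\,w(u_1)\frac1{u_1+u_2}\,w(u_2)\cdots\frac1{u_{n-1}+u_n}\,w(u_n)\,u_n^{a'}\,du_1\cdots du_n,\]
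in which $w_{1j}$ and $w_{2j}$ alternate. Here $n$ is odd for $A$ and $\tilde A$, and even for $B$. This gives the symmetry of $\A$ and, by scaling, its dependence on $R$.

Omit the phases $e^{\pm iR\x_j}$ and apply $-d/dR$ at $R=1$, which inserts the factor $u_1+\cdots+u_n$. Group it as $(u_1+u_2)+(u_3+u_4)+\cdots$ for even $n$ and as $u_1+(u_2+u_3)+\cdots$ for odd $n$. Each pair cancels a denominator and splits the integral in two. With $\ga=\al-\be$ we get
\[(a+a'+1)B_{aa'}=A_{a0}\tilde A_{0a'},\qquad(a+a'+1+\ga)A_{aa'}=A_{a+1,a'}+B_{a0}A_{0a'},\]
and a similar relation for $\tilde A$. Everything follows from these by induction once $A_{00}$ and $\tilde A_{00}$ are known.

Choose $\al',\be'$ with $\al'-\be'=\ga$ and $\al'\be'=A_{00}\tilde A_{00}$. They are $O(\delta_0)$. The relations with $a'=0$ give
\[A_{a0}=A_{00}\,\frac{(1+\al')_a(1-\be')_a}{a!}\qquad\mbox{and so}\qquad
\frac{A_{a0}}{\Gamma(a+1+\ga)}\to\frac{A_{00}}{\Gamma(1+\al')\Gamma(1-\be')}\]
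as $a\to\iy$. On the other hand
\[A_{a0}=\frac{\sin\pi\be}\pi\int_0^\iy u^{a+\ga}e^{-u}\Big(1+\int_0^\iy\frac{y(v)}{u+v}\,dv\Big)du\]
with $y\in L^2$ independent of $a$, and the inner integral is $O(u^{-1/2})$. So the same limit equals $\pi^{-1}\sin\pi\be$. This and its analogue for $\tilde A$ give
\[A_{00}=\frac{\sin\pi\be}\pi\,\Gamma(1+\al')\Gamma(1-\be'),\qquad
\tilde A_{00}=\frac{\sin\pi\al}\pi\,\Gamma(1+\be')\Gamma(1-\al').\]
Multiplying, we find $\sin\pi\al'\sin\pi\be'=\sin\pi\al\sin\pi\be$, that is, $\cos\pi(\al'+\be')=\cos\pi(\al+\be)$. All these numbers are small, so $(\al'+\be')^2=(\al+\be)^2$ and hence $\al'\be'=\al\be$. We may therefore take $(\al',\be')=(\al,\be)$.\qed

\hd{Lemma 4} There are coefficients $c_{k,m}$, independent of $M$ and $R$, such that
\begin{equation}D_R(\s)=E\sum_{|k|^2+m<M}c_{k,m}\,e^{-iR\theta_k}R^{\Omega^k-m}+O(R^{3-M}),\label{small}\end{equation}
the sum being over $m\ge0$. They extend analytically to all $(\al,\be)$ with no $\al_j$ or $\be_j$ a negative integer. Moreover $c_{0,0}=1$, and $c_m:=c_{0,m}$ has the form stated in Theorem 1.

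\hd{Proof} By the Cauchy-Binet formula,
\[\det\,(I-\A\Sigma)=\sum_{|J|=|J'|}(-1)^{|J|}\det\A_{J,J'}\,\det\Sigma_{J',J}.\]
Let $n_{1j},n_{2j}$ be the numbers of indices in $J$ with labels $1j,2j$, and let $n'_{1j},n'_{2j}$ be the same for $J'$. In a nonzero term the block structure of $\A$ forces
\[n_{1j}-n'_{2j}=n'_{1j}-n_{2j}=:k_j,\]
and that of $\Sigma$ forces $\sum k_j=0$. By Lemma 3 the term is a constant times $R^{-d}\prod z_j^{k_j}$, where the integer $d$ is the sum of $a+\frac12$ over the indices in $J$ and in $J'$. For $n$ distinct nonnegative integers $a$ this sum is at least $n^2/2$. Therefore
\[d\ge\tfrac12\sum_j(n_{1j}^2+n_{2j}'^2+n_{1j}'^2+n_{2j}^2)\ge|k|^2.\]
Write $d=|k|^2+m$. The term involves only the derivatives of the $f_j$ at 0 of order at most $d$, so it does not depend on $M$ once $M>d$. Since $|z_j|=1$ and we may assume $|\Omega|\le1$, Lemma 2 and (\ref{Omega}) give (\ref{small}).

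The constant from $\det\A_{J,J'}$ is a polynomial in the exponents, times a factor $A_{00}^{k_j}$ for each $k_j>0$ and $\tilde A_{00}^{-k_j}$ for each $k_j<0$. The minor $\det\Sigma_{J',J}$ is $\prod f_j(0)^{k_j}$ times a polynomial in the derivatives of positive order of the $\log F_j$ at 0. Finally, $\log F_j(\eta)$ is $(V_--V_+)(\x_j+\eta)$ plus a linear function of the exponents. The remaining assertions follow.\qed

For instance, the terms with $d=1$ give
\begin{equation}c_1=-\sum_j\al_j\be_j\,f_j'(0)/f_j(0).\label{c1}\end{equation}
For $\s_{\al,\be}$ we have $f_1'(0)/f_1(0)=-(\al+\be)$, which yields the coefficient in the corollary.

\sect{III. General exponents}

We now need a regularization which approaches $\s$ faster away from the singularities. Fix an integer $n\ge2$, and let $\s_*$ be obtained from (\ref{symbol}) by replacing $\log\rho(u)$ by
\[\sum_{a=1}^n(-1)^{a-1}\binom na\log\rho(u+a\ep).\]
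This multiplies the Fourier transform of $\log\s-V$ by $1-(1-e^{-\ep|x|})^n$. For $p\in\mathbb R^N$ put
\[\om_p(\x)=\prod_j|\rho(\ep+i(\x-\x_j))|^{p_j},\qquad t(\x)=1+\ep^{-1}\min_j|\x-\x_j|,\]
distances being taken modulo $2\pi$ in (T). The following hold uniformly for small $\ep$, bounded exponents and $V$ bounded in $\K_{1/2}$.

(a) $|\s_*^-|\asymp\om_{\Re\al}$ and $|\s_*^+|\asymp\om_{\Re\be}$.

(b) $\log\s-\log\s_*$ is $O(t^{-n})$ where $t\ge2$, and is $(\al_j+\be_j)\log(|\x-\x_j|/\ep)+O(1)$ where $|\x-\x_j|\le\ep$. In particular its $L^1$ norm is $O(\ep)$.

(c) $|E(\s_*)|\asymp\ep^{-\Re\Omega}$.

(d) Any function $\om\asymp\om_pt^a$ is {\it moderate}, meaning that $\om(\x')\le C\om(\x)(1+|\x-\x'|/\ep)^C$.

\noindent Indeed, (a), (d) and the second part of (b) follow from $|\rho(\ep+i\eta)|\asymp\min(1,\ep+|\eta|)$ and the fact that the coefficients above have sum 1. The first part of (b) is the estimate of an $n$th difference by an $n$th derivative. Statement (c) is the computation (\ref{Eep}), in which the cross terms with $V$ are $O(\|\hat V\|_{L^1})$.

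We also fix a Schwartz function $\phi$ with $2\pi\hat\phi=1$ on $[-1,1]$, and set $\phi_R(\x)=R\phi(R\x)$. In (T) this and similar functions are periodized.

\hd{Lemma 5} Let $V$ be smooth. On each compact set of exponents in $\Lambda$ and distinct points $\x_j$, we have $D_R(\s)=O(R^A)$ for some $A$.

\hd{Proof} Take $n=2$ and $\ep=1/R$, and put
\[f=\s_*+(\s-\s_*)*\phi_R,\qquad q(\x)=\sum_j\frac1{1+R^2(\x-\x_j)^2}\asymp t^{-2}.\]
Then $W_R(f)=W_R(\s)$ and $\int(f-\s)=0$. We claim that $|f-\s_*|\le Cq|\s_*|$. Let $\chi$ be a smooth function of compact support equal to 1 on $[-1,1]$. By (b), $\s-\s_*$ is the sum of the distributions $\chi(R(\x-\x_j))\,\s$ and a function which is $O(q|\s_*|)$. By (d), convolution with $\phi_R$ preserves the last bound. Since $\s$ is locally a smooth multiple of a homogeneous distribution, rescaling shows that the convolution of the $j$th distribution with $\phi_R$ is
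\[O\big(R^{-\Re(\al_j+\be_j)}(1+R|\x-\x_j|)^{-a}\big)\]
for every $a$. By (a) and (d) this too is $O(q|\s_*|)$, and the claim is proved. Hence
\[|f|\le\tau:=|\s_*|\,e^{Cq}.\]

If $f-1$ were compactly supported, $\det W_R(f)$ would be the expectation of the product of the values of $f$ at the points of the sine process with density $R/2\pi$. In (T) the same is true, by Heine's formula, with the eigenangles of a random unitary matrix. Such an expectation can only increase in modulus when $f$ is replaced by a majorant of $|f|$. We apply this with $f$ and $\tau$ set equal to 1 outside a large interval, and let the interval grow. Since $f-1,\ \tau-1\in L^2$ and $\tau-\Re f\in L^1$, we obtain
\[|{\det}_2W_R(f)|\le{\det}_2W_R(\tau)\,\exp\frac R{2\pi}\int(\tau-\Re f).\]
For the positive symbol $\tau$ the function $b$ has constant modulus, so $0\le H\tilde H\le I$ in (\ref{BO}) and $D_R(\tau)\le E(\tau)$. Therefore
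\[|D_R(\s)|\le E(\tau)\,\exp\frac R{2\pi}\int(\log\tau-\log|\s|).\]
The integral is $O(1/R)$ by (b). The Fourier transform of $\log\tau-\Re V$ is at most a constant times $((1+|x|)^{-1}+\ep)\,e^{-\ep|x|}$, so $\log E(\tau)=O(\log R)$.\qed

We can now prove Theorem 1. Let $Q_0=(i[-\delta_0,\delta_0])^{2N}$, and let $K$ be a compact subset of a connected open set containing $Q_0$. Then there are a compact subset $K'$ and a number $\vartheta\in(0,1)$ such that every function $\Phi$ analytic in the open set satisfies
\begin{equation}\sup_K|\Phi|\le(\sup_{Q_0}|\Phi|)^\vartheta\,(\sup_{K'}|\Phi|)^{1-\vartheta}.\label{two}\end{equation}
For a small polydisc about 0 this is the two-constants theorem for a slit disc, applied in one variable at a time. The three circles theorem, along chains of balls, extends it to $K$.

Take for the open set the part $\Lambda'$ of $\Lambda$ where no $\al_j$ or $\be_j$ is a negative integer, and for $\Phi$ the remainder in (\ref{small}). By (\ref{Omega}), $\Re\Omega^k$ is bounded above on $K'$ independently of $k$. Together with Lemma 5 this shows that $\Phi=O(R^A)$ on $K'$, where $A$ {\it does not depend on} $M$. So on $K$
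\[\Phi=O\big(R^{\vartheta(3-M)+(1-\vartheta)A}\big).\]
Since $M$ is arbitrary, $D_R(\s)$ has the asymptotic expansion $E\sum c_{k,m}e^{-iR\theta_k}R^{\Omega^k-m}$ throughout $\Lambda'$.

To identify the coefficients, choose the exponents so that none is an integer and the numbers $\Re\Omega^k-m$ are all distinct. Such points are dense, and at them the coefficients are determined by $D_R(\s)$. The expansion applies also to the representation $k$, and $D_R=e^{-iR\theta_k}D_R^k$. Comparing the coefficients of $R^{\Omega^k-m}$ gives
\[E\,c_{k,m}=E^k\,c_m^k,\]
and by continuity this holds on $\Lambda'$. The right side is analytic on all of $\Lambda$. Hence so is $\Phi$, and we may repeat the application of (\ref{two}) with $\Lambda$ in place of $\Lambda'$. This proves Theorem 1, with the stated uniformity.\qed

\sect{IV. Symbols of finite smoothness}

Assume the hypotheses of the first part of Theorem 2, and write $\ga_j=\Re(\al_j-\be_j)$. If $\ga_j-\ga_l>2$, we can change the representation so that these become $\ga_j-2$ and $\ga_l+2$. This preserves the hypotheses and the conclusion, and increases $\Re\Omega$. After finitely many steps we may therefore assume that all $|\ga_j-\ga_l|\le2$.

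Let $P_+$ and $P_-$ be the projections of $L^2$ onto the spaces $H_+$ and $H_-$ of functions with frequencies $x\ge0$ and $x<0$. We shall use the spaces $L^2(\om_p\,d\x)$. For fixed $\ep$ they coincide with $L^2$, so only the uniformity of the estimates is at issue. In general $P_\pm$ are not uniformly bounded on them, and the next lemma, proved in the Appendix, provides a substitute. We write $\zeta(\x)=\x-i\ep t(\x)/2$.

\hd{Lemma 6} Suppose that $-1<p_j\le2s+1$, that no $p_j$ is an odd integer and that all $|p_j-p_l|\le2$. Let $\om=\om_p$, choose integers $m_j\ge0$ with $|p_j-2m_j|<1$, and put
\[r=\prod_j\rho(\ep+i(\x-\x_j))^{m_j},\qquad Q=r^{-1}P_-\,r.\]
Then $Q$ is a projection onto $H_-$, and uniformly for small $\ep$:

(i) $Q$ is bounded on $L^2(\om)$.

(ii) $P_\pm$ are bounded from $L^2(\om)$ to $L^2(\om t^{-2s-1})$.

(iii) $|(P_-f)(\zeta(\x))|^2\le C\,t(\x)^C\,(\ep\,\om(\x))^{-1}\|f\|^2_{L^2(\om)}$.

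(iv) For $\psi\in\K_{1/2}$, the Hilbert-Schmidt norm of $\psi P_--Q\psi$ on $L^2(\om)$ is at most $C(\|\psi\|_{1/2}+\ep^{-s}\|\psi\|_{L^2})$.\medskip

Because $|\ga_j|<s+1$, we can choose $s'$ near $s$ so that both vectors $(s'\mp\ga_j)_j$ satisfy the hypotheses of Lemma 6. Call the corresponding weights $\om_\pm$ and the projections $Q_\pm$. Define $\s_*$ with $n>s+3/2$ and $\ep=L/R$, where $L\ge1$, and put $B=e^{-iR\x}\s_*^-/\s_*^+$. By (a),
\begin{equation}|B|^2\om_+\asymp\om_-.\label{iso}\end{equation}

\hd{Lemma 7} Each point of $\K_s$ has a neighborhood for which the following holds, with some $L$ and all large $R$. For $V$ in the neighborhood there are operators $T_\pm:L^2(\om_\mp)\to L^2(\om_\pm)$, of Hilbert-Schmidt norm at most $1/2$, such that
\[T_\pm=T_\pm P_\mp,\qquad P_\pm T_\pm=P_\pm B^{\pm1}P_\mp.\]

\hd{Proof} We treat $T_+$. The other operator is obtained by the reflection $\x\to-\x$, followed in (T) by multiplication by $e^{-i\x}$. Put $P'=I-Q_+$ and $T_+=P'BP_-$. The identities hold because $Q_+$ has range $H_-$.

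Let $R'=\lfloor R/2\rfloor$, and write $B=B_0B_1$ with $B_0=e^{-iR'\x}e^{V_--V_+}$. Let $\psi=(B_0)_+$. Multiplication by the bounded function $B_0-\psi$ preserves $H_-$, which is the kernel of $P'$. Hence, with $Z=P'B_1P_-$,
\begin{equation}T_+=P'(B_0-\psi)\,Z+Z\,Q_-\psi+P'B_1\,(\psi P_--Q_-\psi).\label{split}\end{equation}
The quantity $\|\psi\|_{1/2}+R^s\|\psi\|_{L^2}$ is at most a constant times the $\K_s$ norm of the part of $e^{V_--V_+}$ with frequencies at least $R'$. This is as small as we like if the neighborhood is small and $R$ is large. By (i), (iv) and (\ref{iso}), so is the Hilbert-Schmidt norm of the last term of (\ref{split}).

It remains to estimate $Z=r^{-1}P_+\,rB_1P_-$, where $r$ belongs to $\om_+$. The function $rB_1$ is analytic between the real axis and the curve $\zeta(\x)$, since its cuts in the lower half-plane lie on the rays $\x_j-i[\ep,\iy)$. On the curve,
\[|(rB_1)(\zeta(\x))|\le C\,|(rB_1)(\x)|\,e^{-Lt(\x)/4}.\]
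Moving the Cauchy integral for $P_+$ to this curve gives
\[Zf=\frac1{2\pi}\int(rB_1)(\zeta)\,(P_-f)(\zeta)\,\frac{e_\zeta}r\,d\zeta,\]
where $e_\zeta(\eta)$ is $1/(i(\zeta-\eta))$ in (W) and $1/(1-e^{i(\eta-\zeta)})$ in (T). The kernel of the functional $(P_-f)(\zeta)$ is comparable in modulus to $e_\zeta$. Thus (iii) says that $\int|e_\zeta|^2/\om\le Ct^C/(\ep\om(\x))$. We use (iii) for $\om=\om_-$, and this form of it for $\om=|r|^2/\om_+$, whose exponents lie in $(-1,1)$. By (\ref{iso}) the weights cancel, and $Z$ has trace norm at most
\[C\ep^{-1}\int t(\x)^Ce^{-Lt(\x)/4}d\x\le C\int_1^\iy t^Ce^{-Lt/4}dt.\]
The constants do not depend on $L$, so this is small for large $L$.\qed

\hd{Lemma 8} For $V$ in such a neighborhood and all large $R$, we have $|D_R(\s)|\le CR^{\Re\Omega}$.

\hd{Proof} For $\s_*$ the operator $H\tilde H$ is unitarily equivalent to the restriction to $H_+$ of $P_+BP_-B^{-1}P_+=P_+T_+T_-$. So the determinant in (\ref{BO}) equals $\det(I-T_+T_-)$, which is bounded. By (c), $D_R(\s_*)=O(R^{\Re\Omega})$.

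To pass to $\s$ we estimate the inverse of $W_R(\s_*)$. We identify this operator with $P\s_*$ on $H_+\cap e^{iR\x}H_-$, where $P$ is the orthogonal projection onto that space. Given $f\in L^2(\om_-)$, solve
\[y_+=Bf-T_+y_-,\qquad y_-=f-T_-y_+,\]
and define $y$ by $\s_*^+y=f-P_-y_--B^{-1}P_+y_+$. By Lemma 7, $P_-(\s_*^+y)=0$ and $P_+(B\s_*^+y)=0$, which means that $y=Py$. Also
\[\s_*y=\s_*^-f-\s_*^-P_-y_--e^{iR\x}\s_*^+P_+y_+,\]
so $W_R(\s_*)y=P(\s_*^-f)$. Thus $W_R(\s_*)$ is onto, and hence invertible. With $\mu=|\s_*^+|^2\om_-$, (ii) and (\ref{iso}) give
\[\int|y|^2\mu\,t^{-2s-1}\le C\int|f|^2\om_-.\]
Now choose $\s_*^-f=\phi_R(\cdot-\eta)$, so that $P(\s_*^-f)$ is the reproducing kernel at $\eta$, and call the solution $Y(\x,\eta)$. By (d) the right side above is $O(R\mu(\eta)|\s_*(\eta)|^{-2})$. Since $y=y*\phi_R$, Schwarz's inequality and (d) give
\begin{equation}|Y(\x,\eta)|\le CR\;t(\x)^{s+1/2}\,\Big(\frac{\mu(\eta)}{\mu(\x)}\Big)^{1/2}\frac1{|\s_*(\eta)|}.\label{Y}\end{equation}

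As $\s-\s_*\in L^1$, the operator $W_R(\s)-W_R(\s_*)$ is trace class. The Fredholm expansion of $\det\,W_R(\s_*)^{-1}W_R(\s)$ yields
\[D_R(\s)=D_R(\s_*)\,e^{\frac R{2\pi}\int(\log\s_*-\log\s)}
\sum_{m=0}^\iy\frac1{m!}\int\det\big(Y(\eta_a,\eta_{a'})\big)\prod_{a=1}^m(\s-\s_*)(\eta_a)\,d\eta_a.\]
The exponential is bounded, by (b). The factors $\mu$ in (\ref{Y}) cancel in the determinants, so by Hadamard's inequality the series is at most
\[\sum_m\frac{m^{m/2}}{m!}\Big(CR\int|\s/\s_*-1|\;t^{s+1/2}\,d\x\Big)^m.\]
The last integral is $O(\ep)$ by (b), because $\Re(\al_j+\be_j)>-1$ and $n>s+3/2$. So the series is bounded.\qed

The first part of Theorem 2 is now immediate. Divide the difference between $D_R(\s)$ and the sum in (\ref{lead}) by $R^{\Omega^*}$. The quotients are analytic functions of $V\in\K_s$. By Lemma 8 they are uniformly bounded, for large $R$, near any given $V$, so by Cauchy's estimate they are equicontinuous there. By Theorem 1 they tend to zero on the dense set of smooth $V$. Hence they tend to zero everywhere.

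For the second part take $\x_1=0$ and $\ga=\al-\be>s+1$, and suppose that $R^{-\al\be}D_R(\s)$ is bounded for every $V\in\K_s$. By Baire's theorem it is uniformly bounded, for integer $R$, on a ball about some smooth $V$. Its differential $\lambda_R$ at this $V$ then satisfies
\begin{equation}|\lambda_R(U)|\le C\|U\|_s.\label{diff}\end{equation}
Since $\s$ is bounded, each $\lambda_R$ extends continuously to $L^2$. Its value at the function $U_y(\x)=\log\rho(-i(\x-y))$ is found by inserting a second singularity at $y$, with exponents $(0,\be_2)$, and differentiating at $\be_2=0$. By its uniformity, (\ref{main}) may be differentiated.

For $k=(-a,a)$ the constant $E^k$ contains the factor $\mathsf G(1+a)\mathsf G(1-a+\be_2)$. This vanishes identically if $a<0$, and has a zero of order $a$ at $\be_2=0$ if $a\ge0$. Only $a=0$ and $a=1$ contribute to the derivative. Since $\ga>1$, we have uniformly for $1\le y\le2$
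\[\lambda_R(U_y)=C_0(y)+C_1(y)\,e^{-iRy}R^{\ga-2}+o(R^{\ga-2}),\]
where $C_0$ and $C_1$ are smooth and $C_1\ne0$. Choose a smooth $\chi$ supported in $(1,2)$ with $\int\chi C_1=1$, and put $U=\int U_y\,e^{iRy}\chi(y)\,dy$. Then $\lambda_R(U)\sim R^{\ga-2}$. But $\hat U(x)$ equals $-2\pi\ell(x)\hat\chi(x-R)$ for $x>0$ and vanishes otherwise, so $\|U\|_s=O(R^{s-1})$. This contradicts (\ref{diff}), and Theorem 2 is proved.\qed

\hd{Remark} For $s=1/2$ the theorem fails in (T) already at $\al-\be=3/2$. Take $\al=1$, $\be=-1/2$, $z=e^{i\x}$ and $e^{-V}=1+\sum_{x\ge1}a_xz^x$, with the sum small in $\K_{1/2}$. The matrix is then of Hessenberg form, and $D_R$ is the coefficient of $z^R$ in $(1-z)^{-1/2}e^{-V}$. The choice $a_x=(R\log R)^{-1/2}(R+1-x)^{-1/2}$, $1\le x\le R$, has bounded norm and contributes at least a constant times $\sqrt{\log R}$ to $R^{1/2}D_R$. By the uniform boundedness principle, $R^{1/2}D_R$ is unbounded for some $V$. We leave the other borderline cases $|\Re(\al_j-\be_j)|=s+1$ undecided.

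\sect{V. Appendix}

Here we prove Lemma 6. Multiplication by $r$ maps $H_-$ onto itself, so $Q$ is a projection onto $H_-$. The exponents of the weight $\om'=\om/|r|^2$ are bounded in modulus by some $\vartheta<1$. It therefore satisfies the $A_2$ condition uniformly in $\ep$. By the theorem of Hunt, Muckenhoupt and Wheeden \cite{HMW}, $P_-$ is uniformly bounded on $L^2(\om')$, and this is (i).

Next we examine $P_--Q=[P_-,r^{-1}]\,r$. Let $y_j(\x)$ be $\ep+i(\x-\x_j)$ in (W) and $\rho(\ep+i(\x-\x_j))$ in (T). By partial fractions, $1/r$ is a combination of 1 and the $y_j^{-m}$, $1\le m\le m_j$, with coefficients independent of $\ep$. The kernel of $[P_-,y_j^{-m}]$ is
\[\frac1{2\pi}\sum_{a=1}^my_j(\x)^{-a}\,y_j(\eta)^{a-m-1},\]
multiplied in (T) by the bounded factor $1-y_j(\x)$. Since $2a-1<p_j$,
\[\int|r\,y_j^{a-m-1}|^2\,\om^{-1}\le C\ep^{2a-1-p_j}.\]
Hence $P_--Q$ is the sum of a fixed number of operators $f\to\lambda(f)\,e$, where $\lambda$ is uniformly bounded on $L^2(\om)$ and $|e|^2\le\ep^{1-p_j}|y_j|^{-2}$ for some $j$. Using first $p_l\ge p_j-2$ and then $p_j\le2s+1$, we get
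\begin{equation}|e|^2\om\le C\ep^{1-p_j}\min(1,\ep t)^{p_j-2}\le C\ep^{-1}\min(\ep^{-1},t)^{2s-1}.\label{e}\end{equation}
As $\int t^{-2}=O(\ep)$, this and (i) give (ii).

For (iii) let $\chi$ be a Schwartz function with $2\pi\hat\chi(x)=e^x$ for $x\le0$, and put $d=\ep t(\x)/2$. Then $(P_-f)(\x-id)$ is the value at $\x$ of the convolution of $P_-f$ with $d^{-1}\chi(\cdot/d)$. Now apply Schwarz's inequality, (ii) and (d).

For (iv) write $\psi P_--Q\psi=\psi(P_--Q)+[\psi,Q]$. By (\ref{e}) the first operator has Hilbert-Schmidt norm $O(\ep^{-s}\|\psi\|_{L^2})$. For the second we need
\[\iint\Big|\frac{\psi(\x)-\psi(\eta)}{\x-\eta}\Big|^2\,\frac{\om'(\x)}{\om'(\eta)}\,d\x\,d\eta\le C\|\psi\|_{1/2}^2.\]
Inequalities of this kind are known for general $A_2$ weights \cite{LLW}, but for ours there is a short proof. Fix a small $\delta$. The part of the integral where $|\x-\eta|\ge\delta$ is $O(\|\psi\|^2_{L^\iy}+\|\psi\|^2_{L^2})$, since $\om'$ and $1/\om'$ are bounded in $L^1+L^\iy$. In the remaining part the ratio of the weights is at most $C\sum_{j,\pm}|(\x-\x_j)/(\eta-\x_j)|^{\pm\vartheta}$. After a translation, and in (T) a smooth cutoff, it suffices to bound
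\[\iint\Big|\frac{\psi(\x)-\psi(\eta)}{\x-\eta}\Big|^2\,\Big|\frac\x\eta\Big|^\vartheta d\x\,d\eta
=\int\frac{J(z)^2\,|z|^\vartheta}{(z-1)^2}\,dz,\qquad J(z)^2=\int|\psi(z\eta)-\psi(\eta)|^2\frac{d\eta}{|\eta|}.\]
With 0 in place of $\vartheta$ this is a constant times $\int|x|\,|\hat\psi|^2$. That disposes of the range $\frac14\le|z|\le4$, and shows that $J$ has $L^2$ norm $O(\|\psi\|_{1/2})$ there. Now $J(z)\le J(z')+J(z/z')$. Averaging over $1\le z'\le2$ gives $J(z)\le C\|\psi\|_{1/2}$ for $\frac12\le|z|\le2$, and iterating gives
\[J(z)\le C\|\psi\|_{1/2}\,(1+|\log|z||)\]
for all $z\ne0$. Since $\vartheta<1$, the rest of the integral is $O(\|\psi\|_{1/2}^2)$ as well.\qed

\end{document}
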